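\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{\bf On the existence of unsteady extreme waves with a Stokes corner}
\author{Claude}
\date{Autonomous unpublished manuscript}

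\begin{document}
\maketitle

\begin{abstract}
We construct time-dependent gravity water waves which are not traveling waves and whose profiles keep a corner of $120^\circ$ throughout an interval of time. The waves are periodic, the water is deep, and the vorticity is any constant. We show that every state which has a Stokes corner and satisfies the Taylor sign condition evolves in this way for a positive time, after an arbitrarily small modification. The profile need not be symmetric, a graph, or close to that of a steady wave. In general the crest accelerates, and the corner is bisected by the apparent gravity.
\end{abstract}

\section{Introduction}

This article is concerned with the question whether the corner of $120^\circ$ at the crest of an extreme water wave can persist in a motion which is not steady.

An incompressible, inviscid fluid occupies a region $\Omega(t)$ of the $(X,Y)$-plane, below a free surface $\mathcal S(t)$. The motion is $2\pi$-periodic in $X$. The velocity ${\bf v}$ and the pressure $p$ satisfy
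\begin{subequations}\label{euler}
\begin{align}
&{\bf v}_t+({\bf v}\cdot\nabla){\bf v}=-\nabla p-(0,g)\quad\text{in }\Omega(t),\\
&\operatorname{div}{\bf v}=0,\quad \operatorname{curl}{\bf v}=\omega\quad\text{in }\Omega(t),\\
&p=0\quad\text{on }\mathcal S(t),\\
&\mathcal S(t)\text{ moves with the normal velocity of the fluid},\\
&{\bf v}+(\omega Y,0)\to0\quad\text{as }Y\to-\infty,
\end{align}
\end{subequations}
where $g\ge0$ and $\omega\in\R$ are constants.

For traveling waves much is known. Stokes \cite{St} predicted a highest wave, with a stagnation point and a corner of $120^\circ$ at each crest. For irrotational flow, its existence was proved by Toland \cite{To}, and the value of the angle by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Pl}. Varvaruca \cite{Va} began the study of extreme waves with vorticity, and showed that the irrotational \emph{Stokes corner flow} is still the only nontrivial symmetric blow-up limit at a crest. Later work removed structural assumptions \cite{VW1,VW2}, excluded cusps \cite{DPY}, and gave further existence results \cite{KL}.

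For the evolution problem there is a theory of a different kind of crest. Kinsey and Wu \cite{KW} and Wu \cite{Wu2} proved well-posedness in a class which allows corners of less than $90^\circ$, and it is noted in \cite{KW} that Stokes' wave lies outside that class. Agrawal \cite{Ag} showed that such corners are rigid and fall freely, the pressure gradient being zero at the tip. C\'ordoba, Enciso and Grubic \cite{CEG1,CEG2} constructed acute corners whose angle changes, and Liu and Pego \cite{LP} investigated the formation of corners numerically. At a Stokes corner the pressure gradient does not vanish, the velocity is only H\"older continuous with exponent $1/2$, and particles enter the crest on one side and leave it on the other in finite time. We know of no earlier solution of (\ref{euler}) with a persistent Stokes corner which is not a traveling wave.

Our main result, Theorem \ref{main}, is stated in Section 2. It says that the states which evolve with a persistent Stokes corner are dense among all states which have such a corner and satisfy the Taylor sign condition. The topology is strong enough to control the tangent to the profile uniformly, and the velocity in $C^{1/2}$. Thus the local structure found in \cite{AFT,Pl,Va} also occurs in unsteady motion, with essentially any global shape and with the corner pointing in any direction.

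In Section 3 we study the time-dependent linearization about the Stokes corner flow. Its stationary part has a pair of imaginary exponents, familiar from the work of Longuet-Higgins and Fox \cite{LF}. The corresponding modes are more singular than the corner itself. A formal count suggests that keeping them absent costs one condition at each instant. We therefore do not prescribe initial data. We solve outwards from the crest, forwards in time downstream and backwards in time upstream, so that the waves arriving at the crest are part of the unknown. The only obstruction would be a singular oscillation of the corner which radiates no waves. Theorem \ref{norad}, the key to the article, excludes this. Its proof shows that an energy density in the Mellin variable is a periodic meromorphic function with more zeros than poles, although it is definite on a segment.

In Section 4 we construct an approximate right inverse for the linearization about a general state, uniformly as the time interval shrinks. In Section 5 a Nash--Moser iteration completes the proof.

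Several tools are borrowed. They are Wu's formula for the Taylor coefficient \cite{Wu1}, the good unknown of the linearized problem (see \cite{La}), Friedrichs' positive systems \cite{Fr}, Kondrat'ev's corner asymptotics \cite{Ko}, the combination of a high-frequency estimate with the inversion of a scale-invariant model (see \cite{Ma}), and iteration with approximate inverses \cite{Ze}.

We do not prove well-posedness: the data have to be adjusted, and the time of existence obtained shrinks with the size of the adjustment. It remains open to characterize the data for which the corner persists, to decide whether it can persist for all time in an unsteady wave, and to treat finite depth or nonconstant vorticity.

\section{A formulation of the problem and the main result}

Let $Z(t)\in\mathbb C$ be the position of a crest. A dot denotes $\partial_t$. We write $\Omega(t)=Z(t)+z(\mathbb C_-,t)$, where $z$ is a conformal mapping in $\zeta=\xi+i\eta$, $\eta<0$. The velocity relative to the crest is $\bar w-\omega\Im z$, where $w$ is holomorphic in $\zeta$. It is required throughout that $z-\zeta$ and $w$ be bounded and $2\pi$-periodic, and that
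\be\label{con}
z(0,t)=w(0,t)=0,\qquad w_\infty:=\lim_{\eta\to-\infty}w=-\overline{\dot Z}-\omega\Im Z.
\ee
Let $G:=\ddot Z+ig$, so that $-G$ is the \emph{apparent gravity} at the crest. Let
\[
q:=\int_0^\zeta wz_\zeta\,d\zeta,\quad h:=\dot q-w\dot z+\bar Gz-i\omega q,\quad
\Theta:=\tfrac12|w|^2-\omega\Im z\Re w.
\]
By Bernoulli's law, Euler's equations hold with $p=-\Re h-\Theta$. Hence, if $z$ is injective, we obtain a solution of (\ref{euler}) provided that, on $\eta=0$,
\be\label{F}
F_1:=\Im\big((\dot z-\bar w+\omega\Im z)\bar z_\xi\big)=0,\qquad F_2:=\Re h+\Theta=0.
\ee

It follows from (\ref{con}) that $h_\zeta\to-i(g+\omega\Re w_\infty)$ as $\eta\to-\infty$. Therefore $F_2$ is periodic and, on $\eta=0$,
\be\label{A}
-p_\eta=\cA+|D|F_2,\qquad \cA:=g+\omega\Re w_\infty+\Theta_\eta-|D|\Theta,
\ee
where $|D|=(-\partial_\xi^2)^{1/2}$. The function $\cA$ involves no time derivatives. The \emph{Taylor sign condition} is that $\cA>0$ on $(0,2\pi)$. When $\omega=0$ and $w$ is not constant it always holds, since then, as in \cite{Wu1},
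\be\label{wu}
\cA(\xi)=g+\frac1{8\pi}\int_0^{2\pi}\frac{|w(\xi)-w(\xi')|^2}{\sin^2((\xi-\xi')/2)}\,d\xi'.
\ee

We say that a pair $(z_0,w_0)$ of functions, holomorphic in $\mathbb C_-$ and continuous on its closure, is a \emph{corner state} if the following hold. The functions $z_0-\zeta$ and $w_0$ are bounded, $2\pi$-periodic, and smooth on $\R\setminus2\pi\mathbb Z$, where $\partial_\xi z_0\ne0$. The mapping $z_0$ is injective on $\overline{\mathbb C_-}$. Finally, there are $\alpha>0$ and $A_0,S_0\in\mathbb C$, with $A_0S_0\in\R\setminus\{0\}$, such that for every $k\ge0$, as $\xi\to0$,
\be\label{state}
(\xi\partial_\xi)^k\Big(\frac{z_0}{(i\xi)^{2/3}}+iA_0\Big)=O(|\xi|^\alpha),\quad
(\xi\partial_\xi)^k\Big(\frac{w_0}{(i\xi)^{1/3}}-S_0\Big)=O(|\xi|^\alpha).
\ee
This means that near the crest the state is a Stokes corner flow of arbitrary strength and orientation. Let $E(\zeta):=1-e^{-i\zeta}$.

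\begin{theorem}\label{main}
Let $(z_0,w_0)$ be a corner state which satisfies the Taylor sign condition. Let $k\ge2$ and $\eps>0$. Then there exist $t_*,\beta>0$ and a solution of {\rm(\ref{con})--(\ref{F})} for $|t|\le t_*$, with $Z\in C^{k+2}$ and
\[
z=z_0+E^{2/3}f_1,\qquad w=w_0+E^{1/3}f_2,
\]
which has the following properties.
\begin{enumerate}
\item[\rm(i)] The functions $f_1,f_2$ are bounded, periodic and holomorphic in $\zeta$. Their derivatives $\partial_t^l(E\partial_\xi)^j$, $l+j\le k$, are continuous, and $\beta$-H\"older in $\xi$. Those with $l=0$ are at most $\eps$ in modulus.
\item[\rm(ii)] For every $t$, the mapping $z$ is injective on $\overline{\mathbb C_-}$ and the Taylor sign condition holds. In particular, the solution gives a solution of {\rm(\ref{euler})}.
\item[\rm(iii)] For every $t$, as $\zeta\to0$,
\[
z=-iA(t)(i\zeta)^{2/3}\big(1+O(|\zeta|^\beta)\big),\quad
w=S(t)(i\zeta)^{1/3}\big(1+O(|\zeta|^\beta)\big),
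\]
where $|A-A_0|\le\eps$, $|S-S_0|\le\eps$, $AS\in\R\setminus\{0\}$ and
\be\label{law}
\ddot Z+ig=i|S|^2/\bar A .
\ee
Thus the profile has a corner of $120^\circ$, bisected by the apparent gravity.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\omega\in\R$, and let $z_0$ be the first component of any corner state. Then there are solutions as in Theorem \ref{main}, with profiles arbitrarily close to $z_0$, for which $\ddot Z\neq0$ at all times. These are not traveling waves.
\end{corollary}

\begin{remark}{\rm
The irrotational extreme wave on deep water is a corner state. For $k=0$, (\ref{state}) follows from \cite{AF}. For $k\geq1$ it follows by local regularity on dyadic annuli and interpolation. Applying Theorem \ref{main} to $(z_0,(1+\eps')w_0)$, with $\eps'>0$ small, gives extreme waves with accelerating crests arbitrarily close to Stokes' wave.}
\end{remark}

The proofs are given in Section 5. We end this section by linearizing $F=(F_1,F_2)$. Let a tilde denote a variation which respects (\ref{con}), and put
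\begin{gather*}
\gamma:=\tilde G,\qquad v:=-\tilde w_\infty,\qquad L(\zeta):=\zeta+iE(\zeta),\qquad \psi:=\tilde z/z_\zeta,\\
P:=\tilde q-w\tilde z+vL,\qquad n:=|z_\xi|^2\Im\psi,\qquad\Phi:=\Re P.
\end{gather*}
Since $L'=E$, the function $P$ is bounded and periodic, and $P(0)=0$. Let $b$ be the real part of $b_*:=(\bar w-\omega\Im z-\dot z)/z_\xi$.

\begin{lemma}\label{lin}
The variation of $F$ is given by
\begin{align*}
\tilde F_1&=\dot n+(bn)_\xi-|D|\Phi-\Im(vE)+e_1,\\
\tilde F_2&=\dot\Phi+b\Phi_\xi+\cA|z_\xi|^{-2}n+\Re\big(\bar\gamma(z-L)\big)\\
&\qquad+\omega\Im P-b\Re(vE)-\omega\Re v\Im L+e_2,
\end{align*}
where $e_1=(F_1\Re\psi)_\xi$ and
\[
e_2=(F_2)_\xi\Re\psi+(|D|F_2)\Im\psi+F_1|z_\xi|^{-2}\Im(P_\xi-vE).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lin}]
Let $P_*:=P-vL$, so that $\partial_\xi P_*=\tilde wz_\xi-w_\xi\tilde z$. Direct differentiation gives
\begin{align*}
\tilde F_1&=\dot n+\partial_\xi\Im\big(P_*+|z_\xi|^2\psi\bar b_*\big),\\
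\tilde F_2&=\Re\big(\dot P_*+b_*\partial_\xi P_*+\bar\gamma z\big)+\omega\Im P_*\\
&\qquad+\Re\big((\dot w+b_*w_\xi+\bar G+\omega\Im w)z_\xi\psi\big).
\end{align*}
The factor multiplying $\psi$ in the last term is $-p_\xi+ip_\eta$. It remains to use (\ref{A}) and the identities $\Im b_*=-F_1|z_\xi|^{-2}$, $\partial_\xi\Im P=-|D|\Phi$ and $\dot v=\bar\gamma-\omega\Im v$.
\end{proof}

\section{On the linearization about the Stokes corner flow}

In this section the two sides of an infinite corner are parametrized by $\xi=\pm e^{3x}$, $x\in\R$. A function on the free surface has two components, indexed by $\pm$, and $\vs$ denotes multiplication by $\pm1$. We use the transform $\hat f(s)=\int e^{-sx}f\,dx$, and write $\tau=\Im s$. For $|\Re s|<3$, the operator $\cN_0:=3|\xi||D|$ acts on even and on odd functions of $\xi$ through the multipliers
\[
N_e(s)=-s\tan(\pi s/6),\qquad N_o(s)=s\cot(\pi s/6).
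\]
This is seen by taking real and imaginary parts of $(i\zeta)^{s/3}$ for real $s$. As Section 4 shows, the relevant operator on pairs $u=(m,\Phi)$ is
\[
\cP_0:=e^x\partial_t+B,\qquad B:=\begin{pmatrix}\vs\partial_x&-\cN_0\\ \sqrt3&\vs\partial_x\end{pmatrix}.
\]

The symbol $B(s)$ splits, according to the parity of $\Phi$, into the two blocks
\[
M_\bullet(s)=\begin{pmatrix}s&-N_\bullet(s)\\ \sqrt3&s\end{pmatrix},\qquad\bullet\in\{e,o\}.
\]
If $s\ne0$ is a zero of $\det M_o$ or of $\det M_e$, then $\cos sy$ or $\sin sy$ is an eigenfunction of $-\partial_y^2$ on $(-\pi/6,\pi/6)$ with the condition $\partial_nf=\sqrt3f$. Hence $s^2$ is real. By inspection of the two axes, the only poles of the inverses in $|\Re s|\le4$ are
\be\label{poles}
M_o^{-1}:\ \pm i\kappa\text{ (simple)};\qquad M_e^{-1}:\ \pm1\text{ (simple)},\ 0\text{ (double)},
\ee
where $\kappa\tanh(\pi\kappa/6)=\sqrt3$, $\kappa>0$.

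Fix $\sigma\in(0,1/4)$ and let $s_0:=3-\sigma$. For real $s$ and $l$, let
\[
H_s^l:=e^{sx}\big(H^l(\R)\times H^{l+1/2}(\R)\big).
\]

\begin{theorem}\label{norad}
Let $\lambda=\pm i$, and let $u=(m,\Phi)\in H^{-1/2}_{-s_0}$ satisfy
\[
(\lambda e^x+B)u=0,\qquad \int_\R e^{3x}m_\pm\,dx=0 .
\]
Then $u=0$.
\end{theorem}

The integrals make sense because the equation gives $u\in H^{-3/2}_{-s_0-1}$.

We use Theorem \ref{norad} to solve a problem with variable coefficients. Let $N\ge1$ be an integer, and let $\theta\ge1$ be a parameter, which will later yield tame estimates. For functions of $(t,x)\in\R^2$, and for $\gamma=\gamma(t)$, let
\begin{align*}
\|u\|_{l,N}&:=\sum_{j+k\le N}\theta^{-j-k}\big\|(1+e^x)^{-k}\partial_t^j\partial_x^ku\big\|_{L^2(\R;H^l_{s_0})},\\
\|\gamma\|_N&:=\sum_{j\le N}\theta^{-j}\big\||D_t|^{-\sigma}\partial_t^j\gamma\big\|_{L^2},\\
|f|_\theta&:=\max_{j+k\le N+4}\theta^{-(j+k-4)_+}\sup|\partial_t^j\partial_x^kf|.
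\end{align*}
Consider the operator
\[
\cP:=e^x\partial_t+\cB,\qquad
\cB:=\begin{pmatrix}\vs V\partial_x+c&-a\cN_0\\ \sqrt3\,a&\vs V\partial_x\end{pmatrix},
\]
with real coefficients, and a real $2\times2$ matrix function ${\bf j}(t,x)$.

\begin{proposition}\label{inner}
Suppose that $V-1$, $a-1$, $c$ and $e^{-3x}{\bf j}-{\rm Id}$ vanish for $x\ge2$ and have $|\cdot|_\theta\le\eps$, where $\eps$ is small depending on $N$ and $\sigma$. Then there is a linear map $f\mapsto(u,\gamma)$, the same for all such $N$ and $\theta$, with
\[
\cP u+(0,{\bf j}\gamma)=f,\qquad \|u\|_{0,N}+\|\gamma\|_N\le C\|f\|_{0,N}.
\]
The constant $C$ depends only on $N$ and $\sigma$.
\end{proposition}

Both proofs depend on the following energy identities. For $s_*=\pm s_0$, let
\[
\Lambda(s):=\big(4-(s-s_*+\tfrac12)^2\big)^{1/2},\qquad
\Lambda_l:={\rm diag}\big(\sqrt3\Lambda^{2l},\Lambda^{2l+1}\big).
\]
With $\langle\cdot,\cdot\rangle$ the Hermitian product of $\mathbb C^4$, linear in the first entry, put
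\[
\Xi_l:=\langle\Lambda_l\hat u,\vs B(s)\hat u\rangle,\qquad
\cQ_l:=\sqrt3|\Lambda|^{2l}|\hat m|^2+|\Lambda|^{2l+1}|\hat\Phi|^2 .
\]
Integrals in $\tau$ are taken on the line $\Re s=s_*$.

\begin{lemma}\label{energy}
Let $\lambda\in i\R\setminus\{0\}$.
\begin{enumerate}
\item[\rm(i)] On $\Re s=s_*$, as $|\tau|\to\infty$, we have $\Im\Xi_l=-\tau(1+O(|\tau|^{-1/2}))\cQ_l$ and
\[
\Re\Xi_l=(s_*-l)\cQ_l-\tfrac12|\Lambda|^{2l+1}|\hat\Phi|^2+O(|\tau|^{-1/2})\cQ_l .
\]
\item[\rm(ii)] Let $H$ be bounded and holomorphic on $s_*-1\le\Re s\le s_*$, and real on the middle line. If $u\in H_{s_*}^{l+1/2}$ and $e^xu\in H_{s_*}^{l-1/2}$, then
\[
\Re\int H(s)\big\langle\Lambda_l\hat u(s),\lambda\vs\hat u(s-1)\big\rangle\,d\tau=0.
\]
\item[\rm(iii)] If $u$ and $f=(\lambda e^x+B)u$ belong to $H^l_{s_*}$, then
\[
\Re\int\langle\Lambda_l\hat u,\vs\hat f\rangle\,d\tau=\int\Re\Xi_l\,d\tau.
\]
\end{enumerate}
\end{lemma}

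\begin{proof}[Proof of Lemma \ref{energy}]
On the line, $\Lambda^k=|\tau|^k(1-ik/(2\tau)+O(\tau^{-2}))$ and $N_\bullet=|\tau|+O(1)$. The diagonal entries of $\vs B$ contribute the factors $\Lambda^k\bar s$, $k=2l,2l+1$. The leading parts of the two off-diagonal terms add up to a purely imaginary number. This gives (i).

In (ii) we may assume, by density, that $u\in C_0^\infty$. The function
\[
H(s)\big\langle\Lambda_l(s)\hat u(s),\vs\hat u(2s_*-1-\bar s)\big\rangle
\]
is holomorphic in the strip and real on the middle line. By Cauchy's Theorem its integral on $\Re s=s_*$ is real, which proves (ii).

For (iii), apply (ii) with $l-1$ in place of $l$ and with
\[
H=\Lambda^2H_\epsilon,\qquad H_\epsilon=\big(1-\epsilon^2(s-s_*+\tfrac12)^2\big)^{-1}.
\]
Since $|H_\epsilon|+|\tau\Im H_\epsilon|\le C$, part (i) allows us to let $\epsilon\to0$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norad}]
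We first show that $\hat u$ decays exponentially. Use Lemma \ref{energy}(ii) with $s_*=-s_0$, $l=-1$ and
\[
H=\frac{H_0}{1+\epsilon H_0},\qquad H_0=\exp\big(-\tfrac{3\pi i}2(s+s_0+\tfrac12)\big).
\]
By the equation, $\int\Re(H\Xi_{-1})\,d\tau=0$. On the line, $-3\pi/4\le\arg H\le0$. For large $\tau>0$, part (i) of the lemma gives
\[
-C\cQ_{-1}\le\Re\Xi_{-1}\le-\cQ_{-1},\qquad\Im\Xi_{-1}\le-\tfrac\tau2\cQ_{-1}.
\]
Hence $\Re(H\Xi_{-1})\le-\frac12|H|\cQ_{-1}$ for $\tau\ge\tau_0$, with $\tau_0$ independent of $\epsilon$. The integral over $\tau\le\tau_0$ is bounded uniformly in $\epsilon$. Letting $\epsilon\to0$, and repeating the argument with $1/H_0$ in place of $H_0$, we obtain
\be\label{decay}
\int e^{3\pi|\tau|/2}\cQ_{-1}\,d\tau<\infty .
\ee

The transform $\hat u$ is holomorphic for $-s_0-1<\Re s<-s_0$. In terms of even and odd parts, let $X=(\hat m_e,\hat\Phi_o)$ and $Y=(\hat m_o,\hat\Phi_e)$. The equation reads
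\be\label{rec}
\lambda Y(s-1)=-M_o(s)X(s),\qquad \lambda X(s-1)=-M_e(s)Y(s).
\ee
It continues $X$ and $Y$ meromorphically to $\mathbb C$. The bound (\ref{decay}) passes, up to powers of $\tau$, to the line $\Re s=-s_0-1$ by (\ref{rec}). It passes to the lines in between by the Phragm\'en--Lindel\"of principle, and then to all lines by (\ref{rec}). By the mean value inequality,
\be\label{decay2}
X(s),\,Y(s)=O(e^{-2\pi|\tau|/3})\quad\text{as }|\tau|\to\infty\text{ in any vertical strip}.
\ee

We next locate the poles in $-3\le\Re s\le0$. The moment conditions are $X_1(-3)=Y_1(-3)=0$. By (\ref{rec}) at $s=-2$, they give
\[
X_2(-2)=-\sqrt3X_1(-2),\qquad Y_1(-2)=\sqrt3Y_2(-2).
\]
The first relation says that $X(-2)$ is in the range of $M_e(-1)$. Hence $Y$ has no pole at $-1$. The second relation and (\ref{rec}) at $s=-1$ give $X_1(-1)=0$. It now follows from (\ref{poles}) that $X$ has at most simple poles at $\pm i\kappa$, and no others in this strip. Moreover,
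\[
Y(s)=\frac{-\lambda}{s^2+\sqrt3N_e(s)}
\begin{pmatrix}sX_1(s-1)+N_e(s)X_2(s-1)\\-\sqrt3X_1(s-1)+sX_2(s-1)\end{pmatrix}.
\]
Thus $Y_1$ has no pole in the strip, and $Y_2$ has at most a simple pole at $0$.

Write $[y,y']=y_1y_2'-y_2y_1'$ and $X^*(s)=\overline{X(\bar s)}$, and similarly $Y^*$. Define
\[
W(s):=[X(s),Y^*(-1-s)].
\]
Since $N_\bullet$ is even, $[M_\bullet(s)y,y']=-[y,M_\bullet(-s)y']$. The pair $X^*,Y^*$ satisfies (\ref{rec}) with $-\lambda$ in place of $\lambda$. Therefore
\be\label{per}
W(s)=[Y(s-1),X^*(-s)]=[X(s-2),Y^*(1-s)]=W(s-2).
\ee
In $-1\le\Re s\le0$, the definition shows that $W$ has at most simple poles at $\pm i\kappa$. There is no pole at $-1$, because $X_1(-1)=0$. In $-2<\Re s<-1$, the function $W(s)=[Y(s+1),X^*(-2-s)]$ is holomorphic. Consequently
\[
(\cos\pi s-\cosh\pi\kappa)\,W(s)
\]
is entire and $2$-periodic. By (\ref{decay2}) it tends to $0$ as $|\tau|\to\infty$. Hence $W\equiv0$.

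On the imaginary axis, however, (\ref{rec}) gives
\[
\lambda W(i\tau)=\sqrt3|X_1|^2+2\tau\Im(X_1\bar X_2)+\tau\coth(\pi\tau/6)|X_2|^2 .
\]
This form is positive definite for $|\tau|<\kappa$. So $X$ vanishes on a segment, and hence identically. By (\ref{rec}), so does $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inner}]
Throughout the rest of the article, $\chi$ is a smooth cut-off function with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\emph{Step 1: one frequency.} Let $\lambda=\pm i$. For $\gamma\in\mathbb C^2$, let
\begin{align*}
\varphi\gamma:&=(0,e^{3x}\gamma)-(\lambda e^x+B)\big(0,\lambda^{-1}(1-\chi(e^x))e^{2x}\gamma\big)\\
&=(0,\chi(e^x)e^{3x}\gamma)-B\big(0,\lambda^{-1}(1-\chi(e^x))e^{2x}\gamma\big).
\end{align*}
This belongs to every $H^l_{s_0}$, since $2<s_0<3$. We claim that
\be\label{one}
(\lambda e^x+B)u+\varphi\gamma=f
\ee
has a bounded linear solution operator from $H^0_{s_0}$ to $H^0_{s_0}\times\mathbb C^2$.

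Under the pairing $\{f,u\}=\sum_\pm\int(f_1\Phi-f_2m)\,dx$, the dual of $H^0_{s_0}$ is $H^{-1/2}_{-s_0}$, and the transpose of $\lambda e^x+B$ is $\lambda e^x-B$. By the Hahn--Banach and Riesz theorems, it suffices to prove that
\be\label{dual}
\|u\|_{H^{-1/2}_{-s_0}}\le C\|(B-\lambda e^x)u\|_{H^{-1/2}_{-s_0}}+C|\{\varphi,u\}|
\quad\text{for }u\in C_0^\infty .
\ee
Suppose that $u_k$ have norm $1$, while $g_k:=(B-\lambda e^x)u_k$ and $\{\varphi,u_k\}$ tend to $0$. By Lemma \ref{energy}(i),(iii) with $l=-1/2$, the norms of $u_k$ in $H^{-2}_{-s_0}$ stay away from $0$. By the equation, $u_k$ is bounded in $H^{-3/2}_{-s_0-1}$. Hence $e^xu_k$ is bounded in $H^{-3/2}_{-2}$. By (\ref{poles}), so is $u_k-B^{-1}g_k=\lambda B^{-1}e^xu_k$. These two bounds control the tails of $u_k$ at $+\infty$ and at $-\infty$. By Rellich's Theorem, a subsequence converges in $H^{-2}_{-s_0}$. Its limit is a nonzero element of $H^{-1/2}_{-s_0}$, with $(B-\lambda e^x)u=0$ and
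\[
0=\{\varphi\gamma,u\}=-\sum\nolimits_\pm\gamma_\pm\int e^{3x}m_\pm\,dx\quad\text{for all }\gamma .
\]
This contradicts Theorem \ref{norad}, and proves (\ref{dual}).

\emph{Step 2: constant coefficients.} Take the Fourier transform in $t$. At the frequency $\nu\neq0$, translate $x$ by $\log|\nu|$ and apply (\ref{one}). We obtain $u_0$ and $\gamma$ such that
\be\label{model}
\cP_0u_0+(0,e^{3x}\gamma^\flat)-B(0,e^{2x}\Gamma)=f,
\ee
where $\gamma^\flat:=\chi(e^x|D_t|)\gamma$ and $\Gamma:=(1-\chi(e^x|D_t|))\partial_t^{-1}\gamma$. The solution operator commutes with $\partial_t$, and
\[
\|u_0\|_{0,0}+\||D_t|^{-\sigma}\gamma\|_{L^2}\le C\|f\|_{0,0}.
\]
By Plancherel's Theorem, the norms $\|\cdot\|_{l,N}$ of $(0,e^{3x}\gamma^\flat)$ and $(0,e^{2x}\Gamma)$ are at most $C_l\|\gamma\|_N$, for every $l$.

Derivatives in $x$ are recovered from the estimate
\be\label{ell}
\|u\|_{l,N}\le C\|\cP_0u\|_{l,N}+C\sum_{j\le N}\theta^{-j}\|\partial_t^ju\|_{l,0}.
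\ee
To see this, note that $\partial_xu=\vs\cP_0u-\vs e^x\partial_tu$, up to a convolution operator of order $1/2$ on the scale $H^l_{s_0}$. That operator is the sum of a smoothing operator and one with a compactly supported kernel. Differentiate the equation $k-1$ times in $x$, multiply by $(1+e^x)^{-k}$, absorb the term of order $1/2$ by interpolation, and use induction on $k$. In particular, $\|u_0\|_{0,N}\le C\|f\|_{0,N}$.

\emph{Step 3: a damped operator.} Let $K=K_0e^{s_0x}(1-\partial_x^2)^{-1/2}e^{-s_0x}$. On $\Re s=s_*=s_0$ we have $|\arg\Lambda|<\pi/8$. By Lemma \ref{energy}(i), the constant $K_0$ can be chosen so large that, for some $c_0>0$,
\be\label{pos}
\Re\big(\Xi_l+\langle\Lambda_l\hat u,\widehat{Ku}\rangle\big)\ge c_0\cQ_l
\quad\text{for all $\tau$, and for }l=0,-1 .
\ee
We recall Lions' lemma \cite[Ch.\ III]{Li}. Let $\mathcal D$ be a subspace of a Hilbert space $\mathcal H$. If a sesquilinear form on $\mathcal H\times\mathcal D$ is continuous in its first entry and coercive on $\mathcal D$, then it represents every bounded antilinear functional on $\mathcal D$.

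Take for $\mathcal D$ the set of $u$ such that $u$ and $e^xu$ lie in every $H^k_{s_0}$. The multiplier $\Lambda_l$ maps $\mathcal D$ onto itself. Testing against $\Lambda_l\mathcal D$, we solve $(\lambda e^x+B+\vs K)u=f$ in $H^l_{s_0}$. Lemma \ref{energy}(iii) gives uniqueness, and a bound independent of $\lambda$. By (\ref{ell}), which also holds with the term $\vs K$, the operator $\cP_0+\vs K$ has a bounded inverse in the norms $\|\cdot\|_{l,N}$, $l=0,-1$.

The same is true of $\cP+\vs K$ for $l=0$. Indeed, $Q:=\vs(\cP-\cP_0)$ satisfies
\[
\Big|\Re\iint\langle\Lambda_0\hat u,\widehat{Qu}\rangle\,d\tau\,dt\Big|\le C\eps\|u\|_{0,0}^2 .
\]
For the terms with $V-1$ this follows from integration by parts and the fact that $[\Lambda,V]$ has order $0$. The two terms with $a-1$ cancel, up to $\Lambda-\cN_0$, which has order $0$. Also, since the coefficients of $Q$ vanish for $x\ge2$,
\[
\theta^{-j}\|[\partial_t^j,Q]u\|_{0,0}\le C\eps\|u\|_{0,N}\quad\text{for }j\le N,
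\]
and $Q$ contributes at most $C\eps\|u\|_{0,N}$ in the proof of (\ref{ell}). Together with (\ref{pos}), this gives $\|u\|_{0,N}\le C\|(\cP+\vs K)u\|_{0,N}$ whenever both sides are finite.

The estimate holds uniformly if $Q$ is replaced by $\mu\Sigma Q\Sigma$, where $0\le\mu\le1$ and $\Sigma$ is an even mollifier in $x$, acting on $e^{-s_0x}u$. These are bounded perturbations, so existence follows by continuity in $\mu$. We then let $\Sigma$ tend to the identity.

\emph{Step 4: conclusion.} Define $u_1$ by $(\cP+\vs K)u_1=(\cP_0+\vs K)u_0$. Then $(\cP_0+\vs K)(u_0-u_1)=(\cP-\cP_0)u_1$, so that
\[
\|K(u_0-u_1)\|_{0,N}\le C\|u_0-u_1\|_{-1,N}\le C\eps\|f\|_{0,N}.
\]
Let $u:=u_1-(0,e^{-x}{\bf j}\Gamma)$. Since $\partial_t\Gamma=\gamma-\gamma^\flat$,
\[
\cP u+(0,{\bf j}\gamma)=\cP_0u_0+\vs K(u_0-u_1)+(0,{\bf j}\gamma^\flat-{\bf j}_t\Gamma)-\cB(0,e^{-x}{\bf j}\Gamma).
\]
By (\ref{model}), this differs from $f$ by at most $C\eps\|f\|_{0,N}$. A Neumann series completes the proof. For real $f$ we take real parts.
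\end{proof}

\section{An approximate right inverse}

Let $(z_0,w_0)$ be as in Theorem \ref{main}. By the symmetry $(t,w,\omega)\mapsto(-t,-w,-\omega)$, we may assume that $A_0S_0>0$. Choose $\sigma\in(0,1/4)$ with $2\sigma\le3\alpha$.

We parametrize $(0,2\pi)$ by
\[
\xi=4\arctan e^{3x},\qquad J:=d\xi/dx=6\operatorname{sech}3x .
\]
The ends $x\to-\infty$ and $x\to+\infty$ are the sides $+$ and $-$ of the crest. Let $\rho(x)>0$ be smooth, even and nonincreasing in $|x|$, with $\rho=\rho_*e^{-|x|}$ for $|x|\ge1$. The constant $\rho_*$ is chosen below. Thus $\rho^3$, $J$ and $|E|$ are comparable. For small $\delta>0$, let
\[
r:=\rho/\delta,\qquad t':=t/\delta\in I:=(-T,T),\qquad\text{so that}\quad\rho\partial_t=r\partial_{t'}.
\]
The number $T\le1$ will be fixed independently of $\delta$. \emph{All constants below are independent of $\delta$.}

Let $\cX^k$ be the space of functions
\[
f=\ell_\pm(t')\chi(r)+r^\sigma(1+r)^{-2\sigma}f_*,\qquad \ell_\pm\in H^k(I),\quad f_*\in H^k(I\times\R),
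\]
with the sum of these norms. The sign refers to the side, and we call $\ell_\pm$ the \emph{limits} of $f$. Let $\cX_0^k$ be the subspace on which $\ell_+=\ell_-$. Let $\cC$ be the class of smooth functions of $x$, independent of $\delta$, which have limits at the two ends and approach them, with all derivatives, at the rate $\rho^{2\sigma}$. Let $\Pi$ be the orthogonal projection onto the periodic functions of $\xi$ which extend holomorphically to $\mathbb C_-$, including the point at infinite depth. The properties of these spaces which we need are collected in the Appendix.

The unknown is $U=(p_1,p_2,p_3)\in\mathbb E^k:=\cX_0^k\times\cX_0^k\times H^k(I)$, with complex components. It determines $Z$ by
\[
\ddot Z+ig=i|S_0|^2/\bar A_0+p_3,\qquad Z(0)=0,\qquad\dot Z(0)=-\overline{w_0(-i\infty)}.
\]
It then determines $w_\infty(t)$ by (\ref{con}), and
\be\label{par}
z=z_0+E^{2/3}\Pi p_1,\quad
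w=w_0+E^{1/3}e^{-i\zeta}\Pi p_2+\big(w_\infty(t)-w_\infty(0)\big)E .
\ee
Thus (\ref{con}) holds, and $F=F(U)$ is a polynomial of degree two. We regard it as a map into
\[
\mathbb F^k:=(1+r)\cX_0^k\times\rho^2(1+r)\cX^k.
\]
The norms of $\mathbb E^k$ and $\mathbb F^k$ are denoted by $\|\cdot\|_k$. Below, $d$ is a sufficiently large absolute integer.

\begin{theorem}\label{inv}
For every integer $M\ge3d$ there exist $T,\eps_0,\delta_0,C>0$ such that the following holds for $\delta\le\delta_0$, $\|U\|_{2d}\le\eps_0$ and $k\le M-d$. First,
\begin{gather}
\|F(U)\|_k\le C(\delta^{2\sigma}+\|U\|_{k+d}),\qquad\|F'(U)\tilde U\|_d\le C\|\tilde U\|_{2d},\label{t1}\\
\|F(U+\tilde U)-F(U)-F'(U)\tilde U\|_d\le C\|\tilde U\|_{2d}^2 .\label{t2}
\end{gather}
Secondly, there is a linear operator $R(U)$ such that
\begin{gather}
\|R(U)f\|_k\le C\big(\|f\|_{k+d}+\|U\|_{k+d}\|f\|_d\big),\label{t3}\\
\|F'(U)R(U)f-f\|_d\le C\|F(U)\|_{2d}\|R(U)f\|_{2d}.\label{t4}
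\end{gather}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{inv}]
\emph{Step 1: the nonlinear map.} Consider the functions
\[
\rho^{-2}z,\qquad\rho z_\xi,\qquad\rho^{-1}w,\qquad\rho^2w_\xi,\qquad\rho^{-3}q,
\]
the non-periodic ones being taken on $|\xi|\le3\pi/2$. By Lemma \ref{app}, each is the sum of an element of $\cC$ and an element of $\cX^k$ of norm $O(\|U\|_{k+d}+\delta^{1-\sigma})$. Every term of $F_1$ and of $\rho^{-2}F_2$ is a product of such functions, of elements of $\cC$ and of $G$, with at most one application of $r\partial_{t'}$. The only term of $F_1$ with nonzero limits is $\Im(wz_\xi)$, and its two limits are equal. Hence $F$ maps into $\mathbb F^k$.

The leading terms in (\ref{state}) solve (\ref{F}) with $\omega=0$ and $G=i|S_0|^2/\bar A_0$. Therefore the contribution of $(z_0,w_0)$ to $(F_1,\rho^{-2}F_2)$ lies in $\cC$ and has zero limits. Its norm is $O(\delta^{2\sigma})$. The product estimates now give (\ref{t1}) and (\ref{t2}).

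\emph{Step 2: normalization.} In the notation of Lemma \ref{lin}, let
\[
V:=\frac{b\rho}J,\quad a^2:=\frac{\rho^2\cA}{\sqrt3J|z_\xi|^2},\quad
c:=V_x-(r\partial_{t'}+V\partial_x)\log a,\quad m:=\frac{aJn}\rho .
\]
Omit $e_1$ and $e_2$, and multiply the two formulae of that lemma by $aJ$ and $\rho$. The linearized equation for $u=(m,\Phi)$ and $\gamma=\tilde p_3$ becomes
\be\label{P}
\cP u+(0,{\bf j}\gamma)+\cR(u,\gamma)=f^\sharp:=(aJf_1,\rho f_2),
\ee
where ${\bf j}\gamma=\rho\Re(\bar\gamma(z-L))$ and
\begin{gather*}
\cP=r\partial_{t'}+\cB,\qquad
\cB=\begin{pmatrix}V\partial_x+c&-a\cN\\ \sqrt3\,a&V\partial_x\end{pmatrix},\qquad\cN=J|D|,\\
\cR(u,\gamma)=\big(-aJ\Im(vE),\ \rho\omega\Im P-VJ\Re(vE)-\rho\omega\Re v\Im L\big).
\end{gather*}
Here $\Im P$ is the conjugate function of $\Phi$ which vanishes at the crest. The function $v$ is obtained by integrating $\gamma$ in $t$, and so carries a factor $\delta$.

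For the state $(z_0,w_0)$ we have, as $\xi\to0$,
\[
b\sim\frac{3|S_0|}{2|A_0|}|\xi|^{2/3},\qquad b|z_\xi|\sim|S_0||\xi|^{1/3},
\]
and
\[
\cA\sim-\frac{|S_0|^2}2|D||\xi|^{2/3}=\frac{|S_0|^2}{\sqrt3}|\xi|^{-1/3}.
\]
We choose $\rho_*$ so that $V\to1$. Since $J\sim3|\xi|$, it follows that $a\to1$. By the Taylor sign condition, $\inf a>0$.

For this state, $V,a,c$ and $\rho^{-3}{\bf j}$ lie in $\cC$. For general $U$ they change by elements of
\be\label{coef}
(1+r)\cX_0^k,\qquad\cX_0^k,\qquad(1+r)\cX_0^k,\qquad\cX^k,
\ee
respectively, of norm $O(\|U\|_{k+d}+\delta^{1-\sigma})$. The limits of $c$ are zero. It is essential here that $\cA$ contains no time derivative: this is why $a$ remains bounded below.

The limits of $\rho^{-2}z_0$ are positive multiples of $-iA_0e^{\pm i\pi/3}$, which are linearly independent over $\R$. After a fixed real linear change of $\gamma$, we may therefore suppose that the two limits of $\rho^{-3}{\bf j}\gamma$ for the state $(z_0,w_0)$ are the two components of $\gamma$.

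\emph{Step 3: solution of {\rm(\ref{P})} in a weighted space.} Let $1\le N\le M$ and $\theta\ge1/T$. Suppose that
\be\label{th}
\|U\|_{d_1+j}\le C_T\eps_0\theta^j\quad\text{for }0\le j\le N,
\ee
where $d_1$ is a large absolute integer and $d\geq 2d_1$. Let
\[
\|u\|:=\sum_{j+k\le N}\theta^{-j-k}\|\partial_{t'}^j\partial_x^k(\rho^{-3}r^\sigma u)\|_{L^2(I;L^2\times H^{1/2})},
\]
and let $\|f\|':=\|(1+r)^{-1}f\|$. We shall choose a number $r_1\le1/4$, then $T$, and then $\eps_0$ and $\delta_0$. By (\ref{coef}), with that order of choices the functions $V/(1+r)$, $c/(1+r)$, $a^{\pm1}$ and $\rho^{-3}{\bf j}$ have $|\cdot|_\theta$ bounded independently of $T$. The constants $C$ in this step are also independent of $T$ and $\theta$.

In the region $r\le e^2$, use $\log r$ as the variable on each side, and divide $u$, $f^\sharp$ and ${\bf j}$ by $\delta^3$. Then $\cP$ has the form considered in Section 3, except that $\cN$ differs from $\cN_0$ by the smooth kernel described in the Appendix. Cut off the deviations of the coefficients from their model values between $r=3$ and $r=e^2$, and extend them in time. They have size $O_T(\eps_0+\delta^{2\sigma})$, so Proposition \ref{inner} applies. Extend $\chi(r)f^\sharp$ from $I$ to $\R$; the extension is uniformly bounded because $\theta T\ge1$. Let $(u^{\rm in},\gamma)$ be the resulting solution, and put
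\[
u^1:=\chi(r)u^{\rm in}-(1-\chi(r))\Big(0,\ r^{-1}{\bf j}\int_0^{t'}\gamma\Big).
\]
Since $\sigma<1/2$, the primitive of $\gamma$ and its first $N$ derivatives, weighted by powers of $\theta^{-1}$, are bounded in $L^2(I)$ by $C\|\gamma\|_N$.

Let $g^1:=f^\sharp-\cP u^1-(0,{\bf j}\gamma)$. The terms which contain $\gamma$ itself cancel. There remain $(1-\chi^2)f^\sharp$, commutators of order $0$, and terms with the primitive of $\gamma$. Hence
\[
\|u^1\|+\|g^1\|'\le C\|f^\sharp\|'.
\]
For $r\le1/2$ we have $g^1=(a(\cN\Phi^1-\cN_0\Phi^{\rm in}),0)$, and $\Phi^1=\Phi^{\rm in}$ for $r\le1$. By the kernel formula (\ref{ker}), the function $\rho^{-3}(\cN\Phi^1-\cN_0\Phi^{\rm in})$ is bounded for $r\le1/2$, with all its $x$-derivatives, as a function with values in $H^N(I)$. Consequently
\be\label{tail}
\|\chi(r/r_1)g^1\|'\le Cr_1^\sigma\|f^\sharp\|' .
\ee

To remove the rest of $g^1$, let $\tilde r:=r+r_1\chi(4r/r_1)$, and solve
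\[
\tilde r\partial_{t'}u^2+\cB u^2=(1-\chi(r/r_1))g^1,\qquad u^2|_{t'=0}=0 .
\]
The coefficients of $\tilde r^{-1}\cB$ are bounded by $C(r_1)$. After conjugation with the weight, $\cN$ equals $(1-\partial_x^2)^{1/2}$ up to an operator of order $0$. The system is therefore symmetrized by the energy
\[
\int\big(\sqrt3m^2+\Phi(1-\partial_x^2)^{1/2}\Phi\big)\,dx .
\]
The usual energy method gives a unique solution. It bounds the terms of $\|u^2\|$ with $j=0$ by $C(r_1)T\|g^1\|'$. The remaining terms are estimated from the equation, by induction on $j$, using $\theta^{-1}\le T$. Thus $\|u^2\|\le C(r_1)T\|f^\sharp\|'$.

Let $\chi_1:=1-\chi(2r/r_1)$ and $u:=u^1+\chi_1u^2$. On the support of $\chi_1$ we have $\tilde r=r$. So the error in (\ref{P}) is
\[
\chi(r/r_1)g^1-[\cB,\chi_1]u^2-\cR(u,\gamma).
\]
The commutator has order $0$. For $\cR$ we use $\rho=\delta r$, Lemma \ref{app}(ii), and the factor $\delta$ in $v$. With (\ref{tail}), the norm $\|\cdot\|'$ of the error is at most
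\[
\big(Cr_1^\sigma+C(r_1)T+C(r_1)\delta^{1-\sigma}\big)\|f^\sharp\|' .
\]
We choose the parameters so that this is at most $\frac12\|f^\sharp\|'$. A Neumann series then gives an exact solution of (\ref{P}), with
\[
\|u\|+\|\gamma\|_N\le C\|f^\sharp\|'.
\]
The solution does not depend on $N$ or $\theta$.

\emph{Step 4: behaviour at the crest.} We claim that $\rho^{-3}u\in\cX^{N-2}$, and that its limits on the two sides are opposite. In this step and the next, derivatives in the norm of $\cX^k$ are weighted by powers of $\theta^{-1}$, as above.

Pass again to the variable $\log r$ on each side, and define $\cX^k$ there by the same formula, for $0<r<\infty$. Divide the first equation of (\ref{P}) by $a$. Then $u^0:=\chi(r)u$ satisfies $(B+B')u^0=g^0$, where
\[
B'=\chi(r/2)\begin{pmatrix}\vs(V/a-1)\partial_x+c/a&0\\ \sqrt3(a-1)&\vs(V-1)\partial_x\end{pmatrix}
\]
and
\[
g^0\in\mathcal Y:=r^3\big(\cX_0^{N-2}\times\cX^{N-2}\big).
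\]
Indeed, $f^\sharp$ and $(0,{\bf j}\gamma)$ contribute elements of $\mathcal Y$. So do $r\partial_{t'}u$ and $\cR$, because $1-\sigma>\sigma$. The term $\chi\cN\Phi-\cN_0(\chi\Phi)$ is $O(r^{-3})$ for large $r$. Near the crest it is $J$ times a function of $\xi$ which is smooth across $0$, so its two limits are equal.

By (\ref{poles}), $B(s)^{-1}$ is holomorphic and $O(|s|^{-1})$ for $|\Re s-3|\le1$. The transform of an element of $\mathcal Y$ is holomorphic in $|\Re s-3|<\sigma$, apart from a simple pole at $3$. Therefore $B^{-1}$ and $\partial_xB^{-1}$ map $\mathcal Y$ boundedly into $r^3\cX^{N-2}$, and the limits are transformed by
\[
M_e^{-1}(3)=\begin{pmatrix}0&1/\sqrt3\\0&0\end{pmatrix},\qquad
M_o^{-1}(3)=\begin{pmatrix}1/3&0\\-\sqrt3/9&1/3\end{pmatrix}.
\]
The first matrix shows that the even part of $\Phi$ has limit zero. The second shows the same for $m$, because the odd part of the first component of an element of $\mathcal Y$ has limit zero.

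By (\ref{coef}), $B'$ maps such functions back into $\mathcal Y$. Moreover, $B'B^{-1}$ has norm $O(\eps_0+\delta^{2\sigma})$, both on $\mathcal Y$ and on the larger space $r^{s_0}L^2$. The two inverses of $1+B'B^{-1}$ therefore agree on $\mathcal Y$. Hence $u^0=B^{-1}(1+B'B^{-1})^{-1}g^0$, which proves the claim. For $r\ge1$ the required bound is that of Step 3.

\emph{Step 5: return to the original unknowns.} By Step 4, the $\xi$-derivatives of $\Phi$ and of $n|z_\xi|^{-2}$ belong to $\cX_0^{N-3}$. Define periodic holomorphic functions, vanishing at $0$, by
\[
P_\zeta=2\Pi\Phi_\xi,\qquad\psi_\zeta=2i\Pi\big(n|z_\xi|^{-2}\big)_\xi .
\]
Let $\tilde z:=\psi z_\zeta$ and $\tilde w:=(P_\zeta-vE)/z_\zeta+\psi w_\zeta$. Then $\tilde w_\infty=-v$. Put
\[
R(U)f:=\big(E^{-2/3}\tilde z,\ e^{i\zeta}E^{-1/3}(\tilde w+vE),\ \gamma\big).
\]
The function $E^{1/3}z_\zeta$ is bounded away from zero in $\overline{\mathbb C_-}$. So the first two components are bounded and holomorphic, and by Lemma \ref{app} they belong to $\cX_0^{N-d_1}$. The corresponding variation has the given $n$, $\Phi$ and $\gamma$. Lemma \ref{lin} now gives
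\[
F'(U)R(U)f-f=(e_1,e_2).
\]
Since $\psi/E$, $\psi_\xi$ and $P_\xi-vE$ are bounded in $\cX_0$ in terms of $R(U)f$, Lemma \ref{app} yields (\ref{t4}).

Finally, take $N=k+d_1$ and $\theta=T^{-1}+(\|U\|_{d_1+N}/\eps_0)^{1/N}$. Then (\ref{th}) holds by interpolation. Multiplying the estimates of Steps 3--5 by $\theta^k$, we find
\[
\|R(U)f\|_k\le C\big(\|f\|_{N+1}+\theta^N\|f\|_0\big).
\]
This implies (\ref{t3}), and completes the proof of Theorem \ref{inv}.
\end{proof}

\section{On the existence of unsteady extreme waves}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k_1:=k+2d$, and choose $M\ge22d$ with $k_1\le\frac25(M-2d)$. Apply Theorem \ref{inv}. Let $\Sigma_\vartheta$ be the smoothing operators of the Appendix. For a large $\vartheta_0$, define $\vartheta_{j+1}=\vartheta_j^{3/2}$, $U_0=0$ and
\[
\tilde U_j:=R(U_j)F(U_j),\qquad U_{j+1}:=U_j-\Sigma_{\vartheta_j}\tilde U_j .
\]
We show by induction that
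\be\label{ind}
\|U_j\|_{2d}\le\eps_0,\qquad\|F(U_j)\|_d\le\vartheta_j^{-5d},\qquad\|U_j\|_M\le\vartheta_j^{5d}.
\ee
For $j=0$ this follows from (\ref{t1}), once $\delta$ is small in terms of $\vartheta_0$.

Suppose that (\ref{ind}) holds up to $j$. By (\ref{t1}) and (\ref{t3}),
\[
\|\tilde U_j\|_0\le C\vartheta_j^{-5d},\qquad
\|\tilde U_j\|_{M-2d}+\|F(U_j)\|_{M-d}\le C\vartheta_j^{5d}.
\]
Interpolation gives
\[
\|\tilde U_j\|_{2d}+\|F(U_j)\|_{2d}\le C\vartheta_j^{-4d},\qquad\|\tilde U_j\|_{k_1}\le C\vartheta_j^{-d}.
\]
Hence $\|U_{j+1}\|_{k_1}\le C\vartheta_0^{-d}$ and $\|U_{j+1}\|_M\le C\vartheta_j^{7d}$. By (\ref{t1}), (\ref{t2}) and (\ref{t4}),
\begin{align*}
\|F(U_{j+1})\|_d&\le C\|F(U_j)\|_{2d}\|\tilde U_j\|_{2d}+C\|(1-\Sigma_{\vartheta_j})\tilde U_j\|_{2d}+C\|\tilde U_j\|_{2d}^2\\
&\le C\vartheta_j^{-8d}+C\vartheta_j^{9d-M}.
\end{align*}
Since $\vartheta_{j+1}^{5d}=\vartheta_j^{15d/2}$, this proves (\ref{ind}) for $j+1$ if $\vartheta_0$ is large.

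Thus $U_j$ converges in $\mathbb E^{k_1}$ to some $U$ with $F(U)=0$ and $\|U\|_{k_1}\le C\vartheta_0^{-d}$. Let $t_*:=\delta T$ and $\beta:=\sigma/3$. Part (i) follows from (\ref{par}), Lemma \ref{app} and Sobolev's inequality, if $\vartheta_0$ is large enough.

The curve $z_0(\R)$ is simple, periodic and piecewise $C^1$, without cusps. So it satisfies a chord-arc condition. Since $|z_\xi/\partial_\xi z_0-1|$ is uniformly small, $z$ is injective on $\R$. By the argument principle it is injective on $\overline{\mathbb C_-}$. The Taylor sign condition holds because $\inf a>0$. This proves (ii).

The expansions in (iii) follow from (i) and (\ref{state}). Letting $\xi\to0$ in $F_1=0$ gives $\Im(AS)=0$. Letting $\xi\to0\pm$ in $|\xi|^{-2/3}F_2=0$ gives
\[
\Re\big(-i\bar GAe^{\pm i\pi/3}\big)+\tfrac12|S|^2=0 .
\]
These two equations are equivalent to (\ref{law}). The bisector of the corner has direction $-iA$, which is that of $-G$. This completes the proof of Theorem \ref{main}.
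\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $w_0=\mu\bar A_0E^{1/3}$, with $\mu>0$. Then $(z_0,w_0)$ is a corner state. By (\ref{wu}) and the asymptotics of $\cA$ in Section 4, the part of $\cA$ which is quadratic in $\mu$ is at least $c_0\mu^2\rho^{-1}$, with $c_0>0$. The part which is linear in $\mu$ is $O(\mu\rho^{-1})$. So the Taylor sign condition holds for large $\mu$. By (\ref{law}), $|\ddot Z+ig|$ is close to $\mu^2|A_0|$, which exceeds $g$ for large $\mu$. Hence $\ddot Z\ne0$.
\end{proof}

\section{Appendix}

We collect the facts about weighted spaces used in Sections 4 and 5.

By definition, $\cX^k$ is a product of ordinary Sobolev spaces. It inherits their interpolation inequalities and their smoothing operators $\Sigma_\vartheta$, which preserve $\cX_0^k$. For $j\le k$ these satisfy
\[
\|\Sigma_\vartheta f\|_k\le C\vartheta^{k-j}\|f\|_j,\qquad\|(1-\Sigma_\vartheta)f\|_j\le C\vartheta^{j-k}\|f\|_k .
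\]
The weight $r^\sigma(1+r)^{-2\sigma}$ and all derivatives of its logarithm are bounded uniformly in $\delta$. Hence the Moser estimates for products and compositions hold uniformly. For the same reason, elements of $\cC$ are uniformly bounded multipliers.

An element of $\cC$ has norm $O(\delta^{-\sigma})$ in $\cX^k$ and $O(1)$ in $(1+r)\cX^k$. If its limits vanish, the latter norm is $O(\delta^{2\sigma})$, because $r^\sigma(1+r)^{2\sigma-1}$ is uniformly bounded in $L^2(dx)$.

Since $\sin((\xi-\xi')/2)=(\sinh3x-\sinh3x')\operatorname{sech}3x\operatorname{sech}3x'$, the usual singular integral for $|D|$ gives
\be\label{ker}
\cN\Phi(x)=\frac9{4\pi}\,{\rm p.v.}\!\!\int\Big(\frac{\Phi(x)-\Phi(x')}{\sinh^2\frac32(x-x')}+\frac{\Phi(x)-\Phi(x')}{\cosh^2\frac32(x+x')}\Big)dx' .
\ee
For two points on the same side, the first kernel is that of $\cN_0$. For two points on opposite sides, the second is. In either case the remaining kernel is $O(\rho(x)^3\rho(x')^3)$ near the crest, with all derivatives, and has the same leading term. Away from the diagonal, the whole kernel and its derivatives are $O(e^{-3||x|-|x'||})$.

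\begin{lemma}\label{app}
The following bounds are uniform in $\delta$.
\begin{enumerate}
\item[\rm(i)] Let $\varpi=r^s(1+r)^{s'-s}$, with $|s|,|s'|<3$. Then $\varpi^{-1}\cN\varpi-(1-\partial_x^2)^{1/2}$ is bounded on every $H^l(\R)$.
\item[\rm(ii)] The conjugate function operator is bounded on $\rho^sH^l(\R)$ for $-3<s<0$. If it is normalized to vanish at $\xi=0$, it is bounded there for $0<s<3$.
\item[\rm(iii)] The projection $\Pi$ is bounded on $\cX_0^k$. So is $f\mapsto\xi^{-1}\int_0^\xi f$, on $|\xi|\le3\pi/2$, and so is $f\mapsto E^{-1}\int_0^\xi f$ for $f$ of mean zero. With the loss of one derivative, $\rho^{-2}\cN\rho^2$ is bounded on $\cX_0^k$ and on $(1+r)\cX^k$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{app}]
Near the diagonal, the operators in (i) and (ii) are standard singular integrals in $x$. Away from it we use Schur's test. For (i), the bound on the kernel in (\ref{ker}) suffices. The kernel of the conjugate function operator is $O(\min\{1,\rho(x')^3/\rho(x)^3\})$. After subtraction of the value at $\xi=0$, it is $O(\min\{1,\rho(x)^3/\rho(x')^3\})$. The same bounds hold for derivatives, and (ii) follows.

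If $\ell$ is the common limit of $f\in\cX_0^k$, the norm of $f$ is equivalent to
\[
\|r^\sigma f\|_{H^k}+\|r^{-\sigma}(f-\ell)\|_{H^k}.
\]
The bound for $\Pi$ therefore follows from (ii) with $s=\mp\sigma$. The bounds for the integrals follow from Hardy's inequality. For $\rho^{-2}\cN\rho^2$, part (i) deals with the remainder $f_*$, since the exponents $2\pm\sigma$ and $3-\sigma$ lie in $(-3,3)$. Finally, by (\ref{ker}),
\[
\rho^{-2}\cN\big(\rho^2\ell_\pm\chi(r)\big)=\ell_\pm'\chi(r)+O(\min\{r,r^{-5}\}),
\]
with all derivatives. Here $\ell'$ is obtained by multiplying the even and odd parts of $\ell$ by $N_e(2)$ and $N_o(2)$. This proves (iii).
\end{proof}

\end{document}
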